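# The sharp threshold for partial alignment of several sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the information-theoretic threshold for partially aligning any fixed number $K$ of correlated Erdős–Rényi graphs of constant average degree. It is given by a finite-dimensional fixed-point equation on the partitions of $\lbrace 1,\dots,K\rbrace$. For every $K\ge3$ and every subsampling probability in $(0,1)$, the threshold lies strictly above the value conjectured by Vassaux and Massoulié, so their conjecture is false. It also lies strictly below the two-graph threshold, and the recoverable fraction of vertices jumps there.

## 1. Introduction

### 1.1 The problem and previous results

Fix $K\ge2$, $\lambda>0$ and $0<s<1$. Sample $G\sim G(n,\lambda/n)$. Give each edge $e$ an independent *label* $S_e\subseteq[K]$ with law $p_S=s^{|S|}(1-s)^{K-|S|}$. Let $\pi_1,\dots,\pi_K$ be independent uniform permutations of $[n]$. We observe $X=(X_1,\dots,X_K)$, where $X_i$ is the image under $\pi_i$ of the edges with $i\in S_e$.

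The *overlap* of an estimator $(\hat\sigma_2,\dots,\hat\sigma_K)$ is the fraction of $x\in[n]$ such that $\hat\sigma_j(x)=\pi_j\pi_1^{-1}(x)$ for all $j$. *Partial alignment* means achieving overlap at least a positive constant with high probability (whp).

The following was known.

* For $K=2$ the threshold is $\lambda=1/s^2$. Impossibility is due to Ganassali, Massoulié and Lelarge [1], and possibility to Ding and Du [2]; see also [3].
* For exact alignment of $K$ graphs of logarithmic degree, the threshold was found by Rácz and Zhang [4] and by Ameen and Hajek [5].
* For partial alignment of $K$ graphs, Vassaux and Massoulié [6] proved impossibility when
$$\lambda<\lambda_0:=\frac1{s\,(1-(1-s)^{K-1})}.$$
They conjectured that partial alignment is possible for all $\lambda>\lambda_0$ [6, Conjecture 1]. In 2026, Ameen and Hajek [7] obtained the same bound from a general reduction to two graphs.

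To my knowledge, the whole interval $\lambda_0<\lambda\le1/s^2$ was open for $K\ge3$. Related recent work treats detection for several graphs [8] and matching of several databases [9].

### 1.2 New results

For a partition $P$ of $[K]$, let $\operatorname{rk}P$ be $K$ minus the number of blocks. Write $0$ for the partition into singletons, $P\vee Q$ for the finest common coarsening, and $P\wedge Q$ for the coarsest common refinement. Let $P|S$ be the partition of $[K]$ that keeps only the relations of $P$ inside $S$. Restriction binds more tightly than $\vee$.

Call a law $\mu$ on partitions a *fixed point* if
$$\bigvee_{j=1}^{d}P_j|S_j\ \sim\ \mu \tag{1}$$
for independent $d\sim\mathrm{Poisson}(\lambda)$, $P_j\sim\mu$ and $S_j\sim p$. For independent $P,P'\sim\mu$ and $S\sim p$, put
$$\Psi(\mu)=\frac\lambda2\,\mathbb E\operatorname{rk}(P|S\vee P'|S)-\mathbb E\operatorname{rk}P .$$
The fixed points form a compact set containing the point mass at $0$. Define
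$$\varphi(\lambda,s)=\max_{\mu\text{ fixed point}}\Psi(\mu)\ge0,\qquad \lambda_c=\inf\lbrace\lambda:\varphi(\lambda,s)>0\rbrace .$$

**Theorem 1 (sharp threshold).** Let $K\ge2$ and $0<s<1$.

(a) If $\lambda<\lambda_c$, then for all $i\ne j$, every estimator of $\pi_j\pi_i^{-1}$ based on $X$ is correct on a fraction of vertices that tends to $0$ in probability.

(b) If $\lambda>\lambda_c$, there are $c>0$ and an estimator with overlap at least $c$ whp.

**Theorem 2.** If $K\ge3$, then $\lambda_0<\lambda_c<1/s^2$. Moreover, one constant $c>0$ works in Theorem 1(b) for all $\lambda$ in some interval $(\lambda_c,\lambda_1]$.

So the conjecture of [6] fails for all $K\ge3$ and $0<s<1$. On the other hand, three graphs can be partially aligned in a range where no two of them can be aligned on their own.

The main step is a formula for the Shannon entropy of the observation, stated for the Poisson version of the model defined in Section 2.

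**Theorem 3.** $H(X)=\big(K\lambda s/2-\varphi(\lambda,s)+o(1)\big)\,n\log n$.

We do not treat $\lambda=\lambda_c$, and we make no claim of computational efficiency.

*Numerical illustration (not used below).* Take $K=3$ and let $s\to0$ with $\gamma=\lambda s^2$ fixed. For symmetric $\mu$, put $x=\mu(1\sim2)$ and $q=e^{-\gamma x}$. Equation (1) becomes $1-x=q^2(2-q)$, and $\Psi=\frac{3\gamma}2(2x-x^2)-2+3q^2-q^3$. This turns positive at $\gamma\approx0.964$, whereas the conjectured value was $1/2$.

### 1.3 Method

Our method is related to an idea of Rácz and Zhang [4], which also appears as transitive closure in [5]. They attach to each vertex a *metagraph* on $[K]$ recording which of its copies are matched, and they combine graphs along paths of this metagraph. For exact alignment, what matters is whether it is connected. Our partitions correspond to its partition into components. Equation (1) is the transitive closure of the matches passed on by a vertex's neighbours.

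A family of such partitions gives a way to compress $X$. We show that the best such compression attains the entropy, and we deduce both halves of Theorem 1 from this.

We also borrow the Aizenman–Sims–Starr scheme [10], pinning [11, 12], and principal partitions of submodular functions [13, 14]. The linear relaxation in Section 4 is inspired by Friedman's maximum excess [15] and by the spectral approach to rank in [16, 17]. We prove what we need from each.

## 2. Preliminaries

**Poisson model.** Let $G$ have $\mathrm{Poisson}(\lambda n/2)$ edges, with independent labels and independent uniform ordered endpoints in $[n]^2$. This multigraph is simple with probability bounded away from $0$. Given that event it is $G(n,\lambda/(n+\lambda))$, which is within total variation distance $o(1)$ of $G(n,\lambda/n)$. Statements that hold whp therefore transfer to the original model.

We use the Poisson model from now on and discard edges with empty label. All degrees are at most $\log n$ with probability $1-n^{-\omega(1)}$.

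**Local limit.** Let $(T,o)$ be the Galton–Watson tree in which each vertex has $\mathrm{Poisson}(\lambda p_S)$ children attached by label $S$, independently for each $S\ne\emptyset$. We use two standard facts.

First, if $f$ depends only on a ball of fixed radius and $|f|\le C(1+\deg)$, then $n^{-1}\sum_vf(G,v)\to\mathbb Ef(T,o)$ in $L^1$. This remains true with independent marks on vertices or edges.

Second, let $\hat T$ consist of two independent copies of $T$ whose roots $o,o'$ are joined by an edge with label $S\sim p$. Then
$$\mathbb E\sum_{u\sim o}f(T,o,u)=\lambda\,\mathbb E[f(\hat T,o,o');\,S\neq\emptyset]. \tag{2}$$
The law of $\hat T$ is symmetric in $o$ and $o'$.

**Partitions as subspaces.** Let $U_P\subseteq\mathbb R^K$ be the space of vectors that sum to zero on every block of $P$. Let $W_S$ be the space of vectors supported on $S$ with sum zero. Then
$$\dim U_P=\operatorname{rk}P,\qquad U_P+U_Q=U_{P\vee Q},\qquad U_P\cap W_S=U_{P|S}.$$
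Since $U_{P\wedge Q}\subseteq U_P\cap U_Q$, rank is submodular. The modular law for subspaces gives
$$(P\vee Q|S)|S=P|S\vee Q|S. \tag{3}$$

**Gluings.** A *gluing* is a family $\mathbf P=(P_v)_{v\in[n]}$ of partitions of $[K]$. Its *gain* is
$$\operatorname{gain}(\mathbf P)=\sum_{e=uv}\operatorname{rk}\big((P_u\wedge P_v)|S_e\big)-\sum_v\operatorname{rk}P_v .$$
Let $\Gamma_n$ be the maximum gain. A gluing defines an equivalence relation $\mathcal A$ on the observed vertices: it identifies $\pi_i(v)$ in $X_i$ with $\pi_j(v)$ in $X_j$ when $i\sim j$ in $P_v$.

A *local rule* computes $P_v$ from a labelled ball of fixed radius around $v$, and outputs $0$ if that ball is not a tree. Its gain divided by $n$ converges in $L^1$ to its *value*
$$\frac\lambda2\,\mathbb E_{\hat T}\operatorname{rk}\big((P_o\wedge P_{o'})|S\big)-\mathbb E_T\operatorname{rk}P_o .$$

**Lemma 4.** (a) A random multiset of $M$ elements from a fixed set of size $O(n^2)$ has entropy at most $\mathbb E[M]\log n+O(n)$.

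(b) For every random gluing,
$$H(X,\mathcal A)\le\big(K\lambda sn/2-\mathbb E\operatorname{gain}(\mathbf P)\big)\log n+O(n).$$

*Proof.* (a) Independent geometric multiplicities with ratio $1/n$ give each multiset of size $M$ probability $n^{-M}e^{-O(n)}$. Entropy is at most cross-entropy.

(b) The relation $\mathcal A$ is generated by $\sum_v\operatorname{rk}P_v$ pairs of vertices. For each edge $e=uv$ and each block $C\subseteq S_e$ of $(P_u\wedge P_v)|S_e$, record $(C,\pi_i(u),\pi_i(v))$ with $i=\min C$. The pairs and records determine $(X,\mathcal A)$. Their total number is $\sum_e|S_e|-\operatorname{gain}(\mathbf P)$. Apply (a). ∎

## 3. Rounding submodular functions to partitions

Let $\mathcal H$ be the compact convex set of monotone submodular functions $h:2^{[K]}\to\mathbb R$ with $h(\emptyset)=0$ and value $1$ on singletons. It contains
$$h_P(B)=|B|-\operatorname{rk}(P|B),$$
the number of blocks of $P$ that meet $B$.

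For any function $h:2^{[K]}\to\mathbb R$, nonempty $A\subseteq[K]$ and $\tau\in[0,1]$, let $R^\tau(h,A)$ be a partition $R$ of $A$ minimizing the cost
$$\sum_{C\in R}(h(C)-\tau).$$
Ties are broken by a fixed order. Put $P^\tau(h)=R^\tau(h,[K])$.

**Lemma 5.** For every $\varepsilon>0$ there is $\delta>0$ with the following property. Suppose $h,h'$ are within $\delta$ of $\mathcal H$ in the sup norm, and differ by at most $\delta$ on all subsets of $S$. Then
$$\Big|\int_0^1\operatorname{rk}P^\tau(h)\,d\tau-\big(K-h([K])\big)\Big|\le\varepsilon,$$
$$\int_0^1\operatorname{rk}\big((P^\tau(h)\wedge P^\tau(h'))|S\big)\,d\tau\ge|S|-h(S)-\varepsilon .$$

*Proof.* First let $h\in\mathcal H$. The minimum cost on $A$ is piecewise linear in $\tau$, with slope $-|R^\tau(h,A)|$. At $\tau=0$ it equals $h(A)$, by subadditivity. At $\tau=1$ it equals $0$, because $h(C)\ge1$ with equality for singletons. Hence
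$$\int_0^1|R^\tau(h,A)|\,d\tau=h(A). \tag{4}$$

Exclude the finitely many $\tau$ at which two partitions of one set, with different numbers of blocks, have equal cost. Let $R$ be a minimizer on $A$ and $R'$ a minimizer on $A'\supseteq A$. We claim that each block of $R$ lies in a block of $R'$.

Suppose instead that $C\in R$ meets exactly the blocks $D_1,\dots,D_t$ of $R'$, with $t\ge2$. Apply submodularity to $C\cup D_1\cup\dots\cup D_{l-1}$ and $D_l$, and sum over $l$. This gives
$$h(D_1\cup\dots\cup D_t)+\sum_lh(C\cap D_l)\le h(C)+\sum_lh(D_l).$$
Both sides have $t+1$ terms. So splitting $C$ in $R$ and merging the $D_l$ in $R'$ does not increase the sum of the two costs. The split partition is then also a minimizer on $A$, contrary to the choice of $\tau$. This proves the claim. Taking $A'=A$ shows that minimizers are unique.

If $h,h'\in\mathcal H$ agree on subsets of $S$, the claim shows that each block of $R^\tau(h,S)$ lies in a block of $P^\tau(h)\wedge P^\tau(h')$. Together with (4), this proves the lemma with $\delta=\varepsilon=0$.

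Finally, if arbitrary functions $h_k$ converge to $h\in\mathcal H$, uniqueness gives $P^\tau(h_k)=P^\tau(h)$ eventually, for almost every $\tau$. Compactness and bounded convergence finish the proof. ∎

## 4. The maximum gain

**Proposition 6.** (a) $\limsup\mathbb E\Gamma_n/n\le\varphi$.

(b) Let $\mu$ be a fixed point attaining $\varphi$. For each $\delta>0$ there is a local rule of value at least $\varphi-\delta$ with $\mathbb P(P_o\ne0)\ge\mu(P\ne0)/(2K)$.

It follows that $\mathbb E\Gamma_n/n\to\varphi$. Adding an edge never decreases $\Gamma_n$, and adding or relabelling an edge changes it by at most $K$. So $\varphi$ is continuous in $(\lambda,s)$ and nondecreasing in $\lambda$. The rule that always outputs one block has positive value for large $\lambda$, so $\lambda_c<\infty$.

### Proof of (a)

A *flow* is an antisymmetric function $y$ on oriented edges with $y(e)\in W_{S_e}$. Its divergence $\partial y(v)$ is the sum of $y$ over the edges leaving $v$.

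**Step 1: a linear relaxation.** Given a gluing, flows with $y(uv)\in U_{(P_u\wedge P_v)|S_{uv}}$ have divergence in $\bigoplus_vU_{P_v}$. Rank–nullity gives $\Gamma_n\le\dim\ker\partial$.

Put $Dy(v)=\partial y(v)/(1+\deg v)$. By Cauchy–Schwarz, $D$ has norm at most $1$ on $\ell^2$. Thus $\dim\ker\partial\le\operatorname{tr}(I-D^*D)^t$ for every $t$. The diagonal blocks of this operator are bounded local functions.

For operators on the edge space and the vertex space of $T$, define respectively
$$\operatorname{Tr}_EA=\tfrac12\,\mathbb E\sum_{e\ni o}\operatorname{tr}A_{ee},\qquad \operatorname{Tr}_VA=\mathbb E\operatorname{tr}A_{oo}.$$
Let $\mathcal N$ be the space of divergence-free $\ell^2$ flows on $T$, and let $\Pi$ be the orthogonal projection onto it. Letting $n\to\infty$ and then $t\to\infty$ gives
$$\limsup\mathbb E\Gamma_n/n\le\operatorname{Tr}_E\Pi .$$
We show that $\operatorname{Tr}_E\Pi=\Psi(\mu^*)$ for a fixed point $\mu^*$.

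**Step 2: the fixed point.** Let $U(T,o)$ be the space of values $\partial y(o)$, over all $\ell^2$ flows with zero divergence away from $o$. It is measurable: a vector belongs to it exactly when the minimal energies needed to realize it on the finite truncations of $T$ stay bounded. If $o$ has children $u_j$, with subtrees $T_j$ and edge labels $S_j$, then
$$U(T,o)=\sum_j\big(U(T_j,u_j)\cap W_{S_j}\big). \tag{5}$$

We claim that $U(T,o)=U_P$ for some partition $P$. Take such a flow $y$, with $\partial y(o)=z$. Form a finite network with a node $(v,i)$ for each $i\in[K]$ and each $v$ of depth less than $r$, and a single node for each vertex of depth $r$. Its arcs are the pairs $(e,i)$ with $i\in S_e$. The coordinates of $y$ form a real flow on this network. It is conserved at depth $r$ because the coordinates of each $y(e)$ sum to zero. So its only sources and sinks are the nodes $(o,i)$.

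Decompose this real flow into directed paths and cycles. Let $y^{ij}$ be the sum of the paths from $(o,i)$ to $(o,j)$. Then $|y^{ij}|\le|y|$ coordinatewise, and
$$\partial y^{ij}(o)=c_{ij}(\mathbf e_i-\mathbf e_j),\qquad z=\sum_{i,j}c_{ij}(\mathbf e_i-\mathbf e_j).$$
Also $y^{ij}(e)\in W_{S_e}$, since the arcs over $e$ form a cut with no source or sink beyond it.

Let $r\to\infty$ along a subsequence on which everything converges pointwise. The limits are $\ell^2$ flows, because they are dominated by $y$. Hence $U(T,o)$ is spanned by the vectors $\mathbf e_i-\mathbf e_j$ that it contains, which proves the claim. By (5), the law $\mu^*$ of $P$ is a fixed point.

**Step 3: the trace.** Put $U_e=\lbrace y(e):y\in\mathcal N\rbrace$ and $U_v=\sum_{e\ni v}U_e$. Let $D_0:\bigoplus_eU_e\to\bigoplus_vU_v$ be the restriction of $D$ to these Hilbert sums. Its kernel is $\mathcal N$.

Its range is dense. Indeed, take $y\in\mathcal N$ and $e=vu$, and keep $y$ only on $e$ and on the side of $u$. The result has divergence $y(v\to u)$ at $v$ and zero elsewhere. Thus $\ker D_0^*=0$.

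For $t\ge1$ we have $\operatorname{Tr}_E(D_0^*D_0)^t=\operatorname{Tr}_V(D_0D_0^*)^t$. To see this, put $A=D_0(D_0^*D_0)^{t-1}$. By the symmetry in (2), both sides equal $\mathbb E\sum_{e\ni o}\operatorname{tr}(A_{oe}(D_0^*)_{eo})$. Consequently
$$\operatorname{Tr}_E(I-D_0^*D_0)^t-\operatorname{Tr}_V(I-D_0D_0^*)^t$$
does not depend on $t$. Comparing $t=0$ with $t\to\infty$ gives
$$\operatorname{Tr}_E\Pi=\tfrac12\,\mathbb E\sum_{e\ni o}\dim U_e-\mathbb E\dim U_o. \tag{6}$$

Let $M_j$ be the summands in (5), and let $e_j=ou_j$. Cutting flows at $e_j$ shows that $U_{e_j}=M_j\cap\sum_{l\ne j}M_l$. So the summation maps on $\bigoplus_jM_j$ and on $\bigoplus_jU_{e_j}$ have the same kernel, and
$$\sum_j\dim U_{e_j}-\dim U_o=\sum_j\dim M_j-\dim U(T,o).$$
Put $M=U_{P|S}$ and $M'=U_{P'|S}$ for independent $P,P'\sim\mu^*$ and $S\sim p$. Using (2), equation (6) becomes
$$\operatorname{Tr}_E\Pi=\lambda\,\mathbb E\dim M-\frac\lambda2\,\mathbb E\dim(M\cap M')-\mathbb E\operatorname{rk}P=\Psi(\mu^*).\qquad∎$$

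### Proof of (b)

Given a rooted tree, place independent samples of $\mu$ at depth $r$. Propagate them upward by $P_v=\bigvee_uP_u|S_{uv}$, where $u$ ranges over the children of $v$. Let $\theta_r$ be the law of the resulting root partition, given the tree. Since $\mu$ is a fixed point, $\theta_r(T,o)$ is a bounded martingale with mean $\mu$. It therefore converges almost surely.

Put $h^r_o=\sum_P\theta_r(P)h_P\in\mathcal H$. This is a local function, and
$$\mathbb E\,h_o^r([K])=K-\mathbb E_\mu\operatorname{rk}P .$$

Now compute $h^r_o$ in $\hat T$. For $B\subseteq S$, identity (3) shows that $h_o^r(B)$ is the mean of $h_{P|S\vee P'|S}(B)$. Here $P$ and $P'$ are drawn independently from $\theta_r$ of one half of $\hat T$ and $\theta_{r-1}$ of the other. Hence $h_o^r(B)-h^r_{o'}(B)\to0$ almost surely, and
$$\mathbb E\big[|S|-h_o^r(S)\big]=\mathbb E_\mu\operatorname{rk}(P|S\vee P'|S).$$

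Let $g(r,\tau)$ be the value of the local rule $P^\tau(h_o^r)$. Lemma 5 gives
$$\liminf_{r\to\infty}\int_0^1g(r,\tau)\,d\tau\ge\Psi(\mu)=\varphi .$$
By (a), $g(r,\tau)\le\varphi$. So the set of $\tau$ with $g(r,\tau)<\varphi-\delta$ has measure tending to $0$.

By (4), $\int_0^1\mathbb E\operatorname{rk}P^\tau(h_o^r)\,d\tau=\mathbb E_\mu\operatorname{rk}P\ge\mu(P\ne0)$. For large $r$, some $\tau$ outside the exceptional set therefore has expected rank at least $\mu(P\neq0)/2$. Since ranks are less than $K$, this rule has both required properties. ∎

## 5. Proof of Theorem 3

The upper bound follows from Lemma 4 and Proposition 6. We prove the lower bound.

Write $\pi_B(v)=(\pi_i(v))_{i\in B}$ and $\pi(v)=\pi_{[K]}(v)$. Fix an integer $L$. Reveal the tuples of $k$ independent uniform vertices, called *pins*, and set
$$Y=(X,\pi(w_1),\dots,\pi(w_k)).$$
Entropies involving $Y$ are computed for fixed $k$ and then averaged over $k\in\lbrace0,\dots,L-1\rbrace$.

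Let $m=(m_S)_{S\ne\emptyset}$ count the edges of each label. In the model with $n$ vertices and fixed counts $m$, define
$$F(n,m)=H(Y),\qquad\alpha_S(n,m)=H(\pi_S(w)\mid Y),\qquad\beta_S(n,m)=H(\pi_S(u),\pi_S(v)\mid Y).$$
Here $w$ is a fresh uniform vertex and $(u,v)$ is a uniform edge of label $S$. Set $\beta_S=0$ if there is no such edge.

Let $F_n,\alpha_{S,n},\beta_{S,n}$ be the averages over the Poisson counts. Both $\alpha_S$ and $\beta_S$ lie in $[0,2K\log n]$. Shifting the counts or their means by $O(1)$ changes their law by $o(1)$ in total variation. Such shifts thus change the averages of $\alpha_S$ and $\beta_S$ by $o(\log n)$.

### 5.1 Adding a vertex

In the model on $n+1$ vertices, let $m^\circ$ count the edges that avoid vertex $n+1$. These counts are independent Poisson variables with means $\lambda p_Sn^2/(2(n+1))$. Put $F^\circ=\mathbb EF(n,m^\circ)$. We compare both $F_n$ and $F_{n+1}$ with $F^\circ$.

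**Edges.** Add a uniform edge $(u,v)$ of label $S$, turning $Y$ into $Y^+$. Let $\xi=(\pi_S(u),\pi_S(v))$. The pairs $(Y,\xi)$ and $(Y^+,\xi)$ determine each other, so
$$F(n,m+1_S)-F(n,m)=H(\xi\mid Y)-H(\xi\mid Y^+)\le2\alpha_S(n,m)-\beta_S(n,m+1_S).$$
The $n$-vertex model arises from $m^\circ$ by adding an independent $\mathrm{Poisson}(\lambda p_S/2+o(1))$ number of edges of each label $S$. Therefore
$$F_n-F^\circ\le\sum_S\lambda p_S\big(\alpha_{S,n}-\tfrac12\beta_{S,n}\big)+o(\log n). \tag{7}$$

**The vertex.** Now let $Y^+$ be the observation, with pins, on $n+1$ vertices. Condition on $m^\circ$, on the labels of the loops at $n+1$, and on the labels $S_1,\dots,S_d$ of its other edges. This can only lower the entropy.

Condition also on the event that no pin equals $n+1$. This costs $o(1)$: the event has probability $1-O(L/n)$, it is independent of the graphs, and the pins carry entropy $O(L\log n)$.

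Delete vertex $\pi_i(n+1)$ from each observed graph and renumber the remaining vertices in order. This gives a sample $Y$ of the $(n,m^\circ)$ model, with permutations $\pi^\circ$. The neighbours $u_1,\dots,u_d$ of $n+1$ are independent and uniform in $[n]$. Put $\xi=(\pi^\circ_{S_j}(u_j))_{j\le d}$.

We use three facts:

* The triples $(Y^+,\pi(n+1),\xi)$ and $(Y,\pi(n+1),\xi)$ determine each other.
* The tuple $\pi(n+1)$ is uniform on $[n+1]^K$ and independent of $(Y,\xi)$.
* Given $Y^+$ and $\pi(n+1)$, the variable $\xi$ has at most $d^{Kd}$ possible values.

Under our conditioning, and after averaging over it, they give
$$H(Y^+)\ge H(Y)+K\log n+H(\xi\mid Y)-H(\pi(n+1)\mid Y^+)-O(1).$$
By vertex symmetry, the subtracted entropy is at most $\alpha_{[K],n+1}+o(1)$.

To bound $H(\xi\mid Y)$, let $a_k\in[0,K\log n]$ be the conditional entropy of a fresh tuple $\pi^\circ(w)$ given the graphs and $k$ pins. For fixed $k$,
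$$I\big(\pi^\circ(u_j);\pi^\circ(u_1),\dots,\pi^\circ(u_{j-1})\mid Y\big)=a_k-a_{k+j-1}.$$
The average over $k$ telescopes to at most $(j-1)K\log n/L$. The chain rule and data processing give
$$H(\xi\mid Y)\ge\sum_{j\le d}\alpha_{S_j}(n,m^\circ)-d^2K\log n/L .$$
The expected number of $j$ with $S_j=S$ is $\lambda p_S+o(1)$. Hence
$$F_{n+1}-F^\circ\ge K\log n+\sum_S\lambda p_S\alpha_{S,n}-\alpha_{[K],n+1}-O(L^{-1}\log n)-o(\log n). \tag{8}$$

Subtract (7) from (8). The sums of $\alpha_{S,n}$ cancel. Summing over $n<N$, and using $H(X)\ge F_N-LK\log N$, we obtain for the $N$-vertex model
$$H(X)\ge\sum_{n<N}\Big(K\log n-\alpha_{[K],n}+\frac\lambda2\sum_Sp_S\beta_{S,n}\Big)-\big(O(L^{-1})+o(1)\big)N\log N. \tag{9}$$

### 5.2 From the posterior to a gluing

For a fresh uniform vertex $w$, let $\nu_B$ be the conditional law of $\pi_B(w)$ given $(Y,m)$. For each vertex $v$, define
$$h_v(B)=-\log_n\nu_B(\pi_B(v)).$$
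This function is monotone, vanishes on $\emptyset$, and equals $1$ on singletons. We check the two hypotheses of Lemma 5.

**Approximate submodularity.** For uniform $v$, conditionally on $(Y,m)$,
$$\mathbb E\,n^{h_v(A\cup B)+h_v(A\cap B)-h_v(A)-h_v(B)}\le\sum_{x}\frac{\nu_A(x_A)\,\nu_B(x_B)}{\nu_{A\cap B}(x_{A\cap B})}=1 .$$
The sum runs over $x\in[n]^{A\cup B}$ with nonzero denominator. By Markov's inequality, the expected number of vertices at which some submodular inequality fails by more than $\eta$ is $O(n^{1-\eta})$.

By compactness, the distance from $h_v$ to $\mathcal H$ tends to $0$ in probability for uniform $v$. The same holds at the endpoints of a uniform edge of any given label, since degrees are at most $\log n$ whp.

**Consistency along edges.** Let $(u,v)$ be a uniform edge of label $S$, and let $\emptyset\ne B\subseteq S$. Let $\rho_B$ be the conditional law of $(\pi_B(u),\pi_B(v))$ given $(Y,m)$, and put
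$$g(B)=-\log_n\rho_B(\pi_B(u),\pi_B(v)).$$
Let $\Delta$ be the maximum degree of $X$. No vertex meets more than $\Delta$ edges of label $S$, so
$$\rho_B(x,x')\le(\Delta n/m_S)\,\nu_B(x).$$
For each $x$, at most $\Delta^K$ values of $x'$ have $\rho_B(x,x')>0$. Thus
$$\mathbb E\big[n^{g(B)-h_u(B)}\mid Y,m\big]\le\Delta^K .$$
Whp $\Delta\le\log n$ and $m_S=\Theta(n)$. The two bounds therefore show that $g(B)-h_u(B)\to0$ in probability. The same argument applies to $h_v(B)$.

**Rounding.** Take one uniform $\tau\in[0,1]$ and set $P_v=P^\tau(h_v)$ for all $v$. We have $g(S)\ge0$ and $\mathbb Eg(S)=\beta_{S,n}/\log n$. Lemma 5 therefore gives, for a uniform edge of label $S$,
$$\mathbb E\operatorname{rk}\big((P_u\wedge P_v)|S\big)\ge|S|-\beta_{S,n}/\log n-o(1).$$
For a uniform vertex, $\mathbb Eh_v([K])=\alpha_{[K],n}/\log n$. These variables are uniformly integrable, since $\mathbb P(h_v([K])>K+t)\le n^{-t}$. So Lemma 5 also gives
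$$\mathbb E\operatorname{rk}P_v=K-\alpha_{[K],n}/\log n+o(1).$$

Since $m_S/n\to\lambda p_S/2$ in $L^1$ and $\sum_Sp_S|S|=Ks$, it follows that
$$\frac{\mathbb E\Gamma_n}n\ge\frac{K\lambda s}2-\frac1{\log n}\Big(K\log n-\alpha_{[K],n}+\frac\lambda2\sum_Sp_S\beta_{S,n}\Big)-o(1).$$
By Proposition 6(a), each summand in (9) is thus at least $(K\lambda s/2-\varphi-o(1))\log n$. Let $N\to\infty$ and then $L\to\infty$. ∎

## 6. Impossibility: proof of Theorem 1(a)

We show that a good estimator would compress additional data too well. A related device is used for databases in [9].

Choose $\lambda<\lambda'<\lambda_c$, so that $\varphi(\lambda',s)=0$. Let $\hat\sigma(X)$ estimate $\pi_j\pi_i^{-1}$, and put
$$A=\lbrace v:\hat\sigma(\pi_i(v))=\pi_j(v)\rbrace .$$
We show that $\mathbb E(|A|/n)^2\to0$. For this we may assume the estimator is deterministic.

Add independent edges of intensity $\lambda'-\lambda$, using the same permutations. This gives a sample $X'$ with parameter $\lambda'$. A new edge with label $\lbrace i,j\rbrace$ and both ends in $A$ can be described by one flagged record rather than two, because $\hat\sigma$ determines its second copy. Lemma 4(a) gives
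$$H(X')\le\Big(\frac{K\lambda's}2-\frac{\lambda'-\lambda}2\,p_{\lbrace i,j\rbrace}\,\mathbb E(|A|/n)^2\Big)n\log n+O(n).$$
Theorem 3 at $\lambda'$ forces $\mathbb E(|A|/n)^2\to0$. ∎

## 7. Possibility: proof of Theorem 1(b)

Let $\omega$ denote the hidden data: $G$, its labels, $\pi$, and the assignment of edges of $X$ to edges of $G$. Parallel edges of $X$ are told apart by a uniformly random numbering. Let $\omega'=(G',\pi',\dots)$ be an independent sample from the posterior of $\omega$ given $X$. Then $(X,\omega')$ has the same law as $(X,\omega)$. Our estimator is
$$\hat\sigma_j=\pi'_j(\pi'_1)^{-1}.$$

We first show that parts of $\hat\sigma$ lie in a short list that does not depend on a held-out set of edges. The held-out edges then certify that many values of $\hat\sigma$ are correct.

By continuity, choose $\varepsilon\in(0,1)$ such that $\varphi(\lambda,s')>0$ for $s'=(1-\varepsilon)s$. Let $\mu$ attain $\varphi(\lambda,s')$, and put
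$$q=\mu(P\ne0)/K^3>0 .$$
Fix a small $\delta>0$. Apply Proposition 6(b) at $(\lambda,s')$ and permute the indices. For each $j\ge2$ this gives a local rule $P^{(j)}$ of value at least $\varphi(\lambda,s')-\delta$, under which $1\sim j$ at the root with probability at least $q$. Let $r$ be the common radius of these rules.

### Step 1: a short list

Colour the edges of $X$ independently white, red or blue, with probabilities $1-\varepsilon$, $\varepsilon/2$ and $\varepsilon/2$. Let $Z$ consist of the white and the blue subgraphs.

The *white graph* is $G'$ with each label reduced to its white copies. It follows the model with parameters $(\lambda,s')$. Apply $P^{(j)}$ to it, and let $\mathcal A_j$ be the resulting relation, defined using $\pi'$. Lemma 4(b) and Theorem 3 give
$$H(\mathcal A_j\mid Z)\le(\delta+o(1))\,n\log n .$$

Call a vertex $w$ of $G'$ *$j$-glued* if $1\sim j$ in $P_w^{(j)}$. Call $v$ *$j$-anchored* if it is joined to a $j$-glued vertex by an edge of label $[K]$ whose copies are all blue. Let $\sigma_j$ be the restriction of $\hat\sigma_j$ to the $\pi_1'$-images of the $j$-anchored vertices.

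Each value of $\sigma_j$ is reached by a blue step in $X_1$, an identification in $\mathcal A_j$, and a blue step in $X_j$. Given $(Z,\mathcal A_j)$, there are thus at most $(1+\Delta^2)^n$ possibilities for $\sigma_j$, where $\Delta$ is now the maximum blue degree. For large $n$, the tuple $\sigma=(\sigma_2,\dots,\sigma_K)$ therefore satisfies
$$H(\sigma\mid Z)\le K\delta\,n\log n .$$
Let $\mathcal L(Z)$ be the set of values of $\sigma$ with conditional probability at least $n^{-\sqrt\delta\,n}$. By Markov's inequality,
$$|\mathcal L(Z)|\le n^{\sqrt\delta\,n},\qquad\mathbb P(\sigma\notin\mathcal L(Z))\le K\sqrt\delta. \tag{10}$$

### Step 2: red edges rarely confirm a false match

Call an edge $f$ of $X_1$ *deceptive* if both of the following hold.

* All copies of its true edge in $G$ are red.
* For some $j$, $\sigma_j$ maps $f$ onto an edge of $X_j$, but differs from $\pi_j\pi_1^{-1}$ at an endpoint of $f$.

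We claim that for large $n$,
$$\mathbb E[\text{number of deceptive edges}]\le C\sqrt\delta\,n,\qquad C=C(K,\lambda). \tag{11}$$

Condition on $\pi$, on the labels and colours of all edges of $G$, and on the endpoints of those edges that are not entirely red. This determines $Z$. The entirely red edges still have independent uniform endpoints. We may assume that $G$ has at most $\lambda n$ edges, as the other case contributes $o(n)$ to (11).

Fix a member $\sigma$ of $\mathcal L(Z)$ and an index $j$. Put $\psi=\pi_j^{-1}\sigma_j\pi_1$, a partial injection. Suppose $e=(u,v)$ gives an edge that is deceptive for this $\sigma_j$. Then either $v=\psi(u)$, or $\psi$ maps $e$ onto another edge $e'$ of $G$. In the second case, draw an arrow from $e$ to one such $e'$.

A loopless graph with out-degrees at most one is 3-colourable. So if there are at least $3t$ such edges, there is a set $J$ of $t$ of them with no arrow inside $J$.

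For fixed $J$, reveal the endpoints of all edges outside $J$. Each edge of $J$ must then fall in a known set of at most $(1+2\lambda)n$ ordered pairs. The probability of having at least $3t$ such edges is therefore at most
$$2^{\lambda n}\big((1+2\lambda)/n\big)^t .$$
Take $t=\lceil2\sqrt\delta\,n\rceil$. A union bound over $j$ and $\mathcal L(Z)$, together with (10), proves (11).

### Step 3: many edges can be tested

Put $\ell=K^2-1$. Call an edge $uv$ of $G'$ a *witness* if the following hold.

1. Each of $u,v$ has exactly $\ell$ other edges. These $2\ell+1$ edges all have label $[K]$ and form a double star with $2\ell$ distinct leaves.
2. After the double star's edges are deleted from the white graph, the $r$-balls around the leaves are disjoint.
3. In that same graph, for every $j\ge2$, each of $u,v$ has at least $K+1$ leaves that are $j$-glued.

In the local limit, the leaves carry independent white trees, and $\ell=(K-1)(K+1)$. So the number of witnesses divided by $n$ converges in probability to a constant that is at least
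$$c_1=\frac{\lambda s^K}2\left(\frac{e^{-\lambda}(\lambda s^Kq)^\ell}{\ell!}\right)^2. \tag{12}$$
This bound does not depend on $\delta$ or $r$.

Call a witness *wrong* if some $\hat\sigma_j$ is incorrect at $\pi_1'(u)$ or $\pi'_1(v)$. Fix $(X,\omega,\omega')$ and an edge $uv$ satisfying condition 1. Let $f$ be its copy in $X_1$. Modify the colouring in two stages:

* Make all copies of the double star's edges blue.
* Then make all copies of the true edge of $f$ in $G$ red.

Suppose $uv$ was a wrong witness. After the first stage, the white graph is the one in conditions 2 and 3. The second stage changes at most $K$ edges of $X$. Each of them spoils at most one leaf, either by lying in that leaf's ball or by being a copy of its attaching edge. So $u$ and $v$ are now $j$-anchored for every $j$. Each $\sigma_j$ maps $f$ to the copy of $uv$ in $X_j$, and hence $f$ is deceptive.

The modification assigns fixed colours to a fixed set of at most $b=K(2\ell+2)$ edges. The modified colouring thus has the original law conditioned on an event of probability at least $(\varepsilon/2)^b$. Therefore
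$$\mathbb P(uv\text{ is a wrong witness}\mid X,\omega,\omega')\le(2/\varepsilon)^b\,\mathbb P(f\text{ is deceptive}\mid X,\omega,\omega').$$
Summing over edges and using (11), the expected number of wrong witnesses is at most $(2/\varepsilon)^bC\sqrt\delta\,n$.

With probability $1-O(\sqrt\delta)-o(1)$, at least $c_1n/2$ witnesses are therefore not wrong. A vertex is an endpoint of at most $\ell+1=K^2$ witnesses, so the overlap is then at least $c_1/K^2$. The estimator, $c_1$ and the implied constant do not depend on $\delta$. Letting $\delta\to0$ proves Theorem 1(b) with $c=c_1/K^2$. ∎

## 8. Proof of Theorem 2

### 8.1 The inequality $\lambda_c>\lambda_0$

Let $\mu$ be a fixed point with $x=\mu(P\ne0)>0$. If $i\sim j$ in the join (1), then either one input already has $i\sim j$, or at least two inputs are nonzero. Hence
$$\mu(i\sim j)\le\lambda s^2\mu(i\sim j)+(\lambda x)^2/2 .$$
Some pair has $\mu(i\sim j)\ge2x/K^2$. So, when $\lambda s^2<1$,
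$$x\ge\frac{4(1-\lambda s^2)}{K^2\lambda^2}. \tag{13}$$

There is no nonzero fixed point at $\lambda_0$. Indeed, let $a_i$ be the probability that $i$ is not a singleton of $P$. Then $i$ is not a singleton of $P|S$ with probability at most $s(1-(1-s)^{K-1})\,a_i=a_i/\lambda_0$. Equation (1) gives $a_i\le1-e^{-a_i}$, so $a_i=0$.

Suppose $\lambda_c\le\lambda_0$. Then nonzero fixed points exist for every $\lambda>\lambda_0$. For $K\ge3$ we have $\lambda_0s^2<1$. By (13), a subsequential limit of these fixed points as $\lambda\downarrow\lambda_0$ is a nonzero fixed point at $\lambda_0$. This is a contradiction.

### 8.2 The inequality $\lambda_c<1/s^2$

By continuity, it suffices to prove $\varphi>0$ at $\lambda=1/s^2$. We show that transitive closure turns a tiny density of initial matches into a gluing of positive value.

**The process.** At each vertex $v$, choose each of the pairs $12$, $13$, $23$ independently with probability $1-e^{-\eta}$. Let $P_v^0$ be the partition they generate. On a tree, define $Q^{-1}_{v\to u}=0$, $Q^0_{v\to u}=P^0_v$, and
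$$Q^{t+1}_{v\to u}=P_v^0\vee\bigvee_{w\sim v,\ w\ne u}Q^t_{w\to v}|S_{wv},\qquad P_v^{t+1}=P_v^0\vee\bigvee_{w\sim v}Q^t_{w\to v}|S_{wv}.$$
These partitions become coarser as $t$ grows. By (3),
$$P_u^t|S_{uv}=Q^t_{u\to v}|S_{uv}\vee Q^{t-1}_{v\to u}|S_{uv}. \tag{14}$$
Since $Q^{t-1}_{v\to u}$ refines $P_v^t$, it follows that
$$P_v^{t+1}=P_v^t\vee\bigvee_{u\sim v}P_u^t|S_{uv}.$$
Each $P^t$ is a local rule with independent marks. Its value $g_t$ is at most $\varphi$ by Proposition 6(a), and $g_0\ge-3\eta$.

**The value increases.** For an edge $uv$ of label $S$, put $A=P^t_u|S$ and $A'=P^t_v|S$. From time $t$ to time $t+1$, the edge's term in the gain rises from $\operatorname{rk}(A\wedge A')$ to at least $\operatorname{rk}(A\vee A')$. The rank at $v$ rises by at most the sum, over its edges, of $\operatorname{rk}(A\vee A')-\operatorname{rk}A'$. Charge these increases to the edges using (2). The net change per edge is at least
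$$\operatorname{rk}A+\operatorname{rk}A'-\operatorname{rk}(A\vee A')-\operatorname{rk}(A\wedge A')\ge0 .$$

Some edges give strictly more. Suppose $S\cap\lbrace1,2,3\rbrace=\lbrace1,2\rbrace$, and both messages along the edge first have $1\sim2$ at time $t+1$. Then $A=A'=0$ by (14), so the edge is charged nothing, yet its term becomes $1$. The two messages are independent. With $x_t=\mathbb P(1\sim2\text{ in }Q^t)$ and $\lambda s^2=1$, we get
$$g_{t+1}\ge g_t+\frac{1-s}2\,(x_{t+1}-x_t)^2. \tag{15}$$

**One increment is large.** Let $y_t$ be the probability that $1\sim2\sim3$ in $Q^t$, and put $z_t=\eta+x_t$. Regard each initial pair as a $\mathrm{Poisson}(\eta)$ number of inputs. Then the inputs to $Q^{t+1}$ equal to a given pair form a Poisson number with mean $z_t-sy_t$. Those joining all three indices form a Poisson number with mean $sy_t$. These four numbers are independent, so
$$1-x_{t+1}=e^{-z_t}\Big(1-\big(1-e^{-(z_t-sy_t)}\big)^2\Big),\qquad y_t\le y_{t+1}\le sy_t+3z_t^2 .$$

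The second relation gives $y_t\le3z_t^2/(1-s)$. The first then gives $x_{t+1}=z_t+z_t^2/2+O_s(z_t^3)$. So there is $\zeta=\zeta(s)\in(0,1)$ such that
$$z_{t+1}\ge\eta+z_t+z_t^2/4\qquad\text{whenever }z_t\le\zeta .$$

For small $\eta$ we have $z_0\le\zeta$, and there is a last $t$ with $z_t\le\zeta$. If $z_t\ge\zeta/2$, the next increment is at least $\zeta^2/16$. Otherwise it is at least $\zeta/2$. By (15),
$$\varphi(1/s^2,s)\ge-3\eta+(1-s)\zeta^4/512 .$$
This is positive for small $\eta$, so $\lambda_c<1/s^2$.

### 8.3 The jump

Choose $\lambda_1\in(\lambda_c,1/s^2)$. For $\lambda\in(\lambda_c,\lambda_1]$, apply (13) at the parameters $(\lambda,s')$ of Section 7. Whatever the choice of $\varepsilon$,
$$q\ge\frac{4(1-\lambda_1s^2)}{K^5\lambda_1^2}.$$
By (12), the overlap $c_1/K^2$ is bounded below uniformly on this interval. ∎

## References

1. L. Ganassali, L. Massoulié, M. Lelarge. Impossibility of partial recovery in the graph alignment problem. COLT 2021; arXiv:2102.02685.
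2. J. Ding, H. Du. Matching recovery threshold for correlated random graphs. *Ann. Statist.*, 2023; arXiv:2205.14650.
3. L. Vassaux. Graph alignment in sparse inhomogeneous models via self-overlap. arXiv:2607.14948.
4. M. Z. Rácz, J. Zhang. Harnessing multiple correlated networks for exact community recovery. NeurIPS 2024; arXiv:2412.02796.
5. T. Ameen, B. Hajek. Exact random graph matching with multiple graphs. Preprint, 2024.
6. L. Vassaux, L. Massoulié. The feasibility of multi-graph alignment: a Bayesian approach. arXiv:2502.17142.
7. T. Ameen, B. Hajek. Converse bounds for multiple graph alignment and correlation detection based on last matching. arXiv:2608.14450.
8. D. Ochoa. A detection threshold for correlated multi-graphs. MIT UROP+ paper, 2026.
9. R. Wang, J. Hu. Shared information governs multi-view planted matching. arXiv:2611.32892.
10. M. Aizenman, R. Sims, S. Starr. Extended variational principle for the Sherrington–Kirkpatrick spin-glass model. *Phys. Rev. B*, 2003.
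11. A. Montanari. Estimating random variables from random sparse observations. *Eur. Trans. Telecommun.*, 2008.
12. A. Coja-Oghlan, F. Krzakala, W. Perkins, L. Zdeborová. Information-theoretic thresholds from the cavity method. *Adv. Math.*, 2018.
13. H. Narayanan. The principal lattice of partitions of a submodular function. *Linear Algebra Appl.*, 1991.
14. C. Chan et al. Multivariate mutual information inspired by secret-key agreement. *Proc. IEEE*, 2015.
15. J. Friedman. Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture. *Mem. Amer. Math. Soc.*, 2015.
16. C. Bordenave, M. Lelarge, J. Salez. The rank of diluted random graphs. *Ann. Probab.*, 2011.
17. D. Aldous, R. Lyons. Processes on unimodular random networks. *Electron. J. Probab.*, 2007.
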